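\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\g}{\mathrm g}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title{Recognizing surface groups without finiteness assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group and let $k$ be a field. We prove that $H^2(G,kG)$ contains a non-zero finite-dimensional $G$-invariant subspace if and only if $G$ is a virtual surface group. This removes the hypothesis $FP_2$ from theorems of Farrell and Bowditch. The result follows from a geometric one: virtual surface groups are the only finitely generated groups whose Cayley graphs admit a coarse winding number. The proof uses random walks in the amenable case and the linear isoperimetric inequality in the non-amenable case.
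\end{abstract}

\maketitle

\section{Introduction}

The cohomology of a group $G$ with coefficients in its group algebra $kG$ describes the topology of $G$ at infinity. Right multiplication on $kG$ makes each $H^n(G,kG)$ a $G$-module. In degree one this module is understood through the theory of ends \cite{Hopf}. In particular, for finitely generated $G$ it has a non-zero finite-dimensional invariant subspace exactly when $G$ is virtually $\Z$.

In degree two, the role of $\Z$ is played by the fundamental groups of closed aspherical surfaces. A group containing one of them with finite index is called a \emph{virtual surface group}. Farrell \cite{Far74} showed that if $G$ is finitely presented and is not a torsion group, then invariant subspaces of $H^2(G,\mathbb F_2G)$ have dimension $0$, $1$ or $\infty$. In his work on the Seifert conjecture, Bowditch \cite{Bow} proved that a group of type $FP_2$ over a field $k$ is a virtual surface group as soon as $H^2(G,kG)$ has a one-dimensional invariant subspace. More recently, Margolis \cite{Mar} showed, for all countable groups, that the first non-zero space $H^n(G,kG)$ has dimension $1$ or $\infty$, and that dimension $1$ forces coarse Poincar\'e duality.

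To our knowledge, it has remained open whether the theorem on invariant subspaces holds for all finitely generated groups, as it does in degree one. The difficulty is that, without a finiteness assumption, a non-zero class in $H^2(G,kG)$ can vanish in the compactly supported cohomology of every Rips complex of $G$. Such classes exist in the lamplighter group, for example. They form a $\varprojlim^1$ term, which is either zero or uncountable \cite{Gray}. They are therefore absent when $H^2(G,kG)$ is countable, but the existence of a small invariant subspace does not exclude them in any evident way. We settle the problem.

\begin{thm}\label{main}
Let $G$ be a finitely generated group and let $k$ be a field. Then $H^2(G,kG)$ contains a non-zero finite-dimensional $G$-invariant subspace if and only if $G$ is a virtual surface group.
\end{thm}

Finite generation cannot be replaced by countability, see Example~\ref{ex}. On the other hand, the field can be replaced by the integers.

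\begin{cor}\label{domain}
Let $\Lambda$ be an integral domain and let $G$ be a finitely generated group that is not a virtual surface group. Then every non-zero $G$-invariant submodule of $H^2(G,\Lambda G)$ has infinite rank over $\Lambda$.
\end{cor}

Theorem~\ref{main} is derived from a geometric statement in which no equivariance is assumed. Let $\Gamma$ be the Cayley graph of $G$ with respect to a finite generating set, and let $Z_1$ be the space of (finite) $1$-cycles in $\Gamma$ with coefficients in $k$. A cycle \emph{avoids} a set of vertices $K$ if no edge in its support has an endpoint in $K$. We write $B(x,R)$ for the closed ball of radius $R$ about $x$.

\begin{defn}\label{wind}
A \emph{winding number} on $\Gamma$ is a linear map $z\mapsto w_z$ from $Z_1$ to the space of finitely supported functions $G\to k^d$, for some $d\ge1$, with the following properties.
\begin{enumerate}
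\item[(W1)] There is $\kappa\in\mathbb N$ such that $w_z(x)=w_z(y)$ whenever $x$ and $y$ are adjacent and $z$ avoids $B(x,\kappa)$.
\item[(W2)] For every $R$ there is $L$ such that, for every $x\in G$, some cycle $z$ lies in $B(x,L)$, avoids $B(x,R)$, and satisfies $w_z(x)\ne0$.
\end{enumerate}
\end{defn}

\begin{thm}\label{geom}
The Cayley graph of a finitely generated group $G$ admits a winding number if and only if $G$ is a virtual surface group.
\end{thm}

The new part of the proof, given in Section~\ref{sec:fp}, shows that a winding number forces $G$ to be finitely presented. After that we can apply Bowditch's theorem. A winding number associates to each loop or line in $\Gamma$ a function that is locally constant away from it. If this function can be cut into two parts, one following each direction of the line, then (W2) fails. For amenable groups that are not virtually nilpotent, we make such a cut along a two-sided random walk. For non-amenable groups that are not finitely presented, we make it along a long isometrically embedded cycle.

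The use of winding numbers to recognize planar groups is due to Bowditch \cite{Bow}, and the use of random walks for this purpose goes back to Mess \cite{Mess}. Our argument in the amenable case is related to the theorem of Benjamini and Schramm \cite{BS} that transient planar graphs of bounded degree carry non-constant harmonic functions of finite energy.

\section{Preliminaries}

Fix a finite generating set $S$ of $G$. The graph $\Gamma$ has vertex set $G$ and an edge $(x,s)$ from $x$ to $xs$ for all $x\in G$ and $s\in S$. Paths may traverse edges in either direction. We denote by $N_R(U)$ the closed $R$-neighborhood of a set of vertices, or of a path, $U$. A \emph{cochain} is a function on the edges, extended linearly to $1$-chains. For a function $f$ on $G$ we put $df(x,s)=f(xs)-f(x)$. A cochain vanishes on all cycles if and only if it has the form $df$, and then $f$ is unique up to an additive constant.

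In the next two lemmas, chains have coefficients in a commutative ring $\Lambda$. A linear map $\omega\colon Z_1\to\Lambda^d$ is \emph{local} if it is the restriction of a finitely supported cochain. It is \emph{admissible} if, for every $z\in Z_1$, we have $\omega(gz)=0$ for all but finitely many $g\in G$.

\begin{lem}\label{local}
If $\omega$ vanishes on all cycles avoiding a finite set $K\subseteq G$, then $\omega$ is the restriction of a cochain supported on the edges meeting $K$. Consequently, $\omega$ is local if and only if it vanishes on all cycles avoiding some ball.
\end{lem}

\begin{proof}
Let $E$ be the set of edges meeting $K$. Collapsing all other edges of $\Gamma$, we obtain a finite graph $\overline\Gamma$ with edge set $E$. Forgetting the coefficients outside $E$ maps $Z_1$ onto the cycle module of $\overline\Gamma$, and the kernel consists of the cycles avoiding $K$. So $\omega$ factors through the cycle module of $\overline\Gamma$. This module is a direct summand of $\Lambda^E$, which proves the first claim. The second follows.
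\end{proof}

\begin{lem}\label{H2}
The module $H^2(G,\Lambda G)$ is the quotient of the module of admissible maps $Z_1\to\Lambda$ by the submodule of local ones. An element $g\in G$ acts by sending $\omega$ to the map $z\mapsto\omega(gz)$.
\end{lem}

\begin{proof}
The chain modules $C_0$ and $C_1$ of $\Gamma$ are free over $\Lambda G$, and the sequence $0\to Z_1\to C_1\to C_0\to\Lambda\to0$ is exact. Hence $H^2(G,\Lambda G)$ is the cokernel of the restriction $\Hom_G(C_1,\Lambda G)\to\Hom_G(Z_1,\Lambda G)$. The formula $\varphi(z)=\sum_g\omega(g^{-1}z)\,g$ gives a bijection between equivariant maps $\varphi\colon Z_1\to\Lambda G$ and admissible maps $\omega$. Since there are finitely many orbits of edges, the same formula identifies $\Hom_G(C_1,\Lambda G)$ with the finitely supported cochains. Finally, the coefficient of $1$ in $\varphi(z)g$ is $\omega(gz)$.
\end{proof}

We now recall some facts about the simple random walk $(X_n)$ on $\Gamma$; see \cite{LP} for background. Let
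\[
\g(x,y)=\sum_{n\ge0}\Prob_x(X_n=y),\qquad \g_2(x)=\sum_{y\in G}\g(1,y)\g(y,x).
\]
The function $\g$ is symmetric. Suppose that $G$ is not virtually nilpotent. By the theorems of Gromov \cite{Gro} and Varopoulos \cite[Chapter VI]{VSC}, the probability $\Prob_1(X_n=1)$ decays faster than every power of $n$. Therefore the walk is transient and
\begin{equation}\label{l2}
\sum_x\g(1,x)^2\le\sum_x\g_2(x)^2=\sum_{n\ge0}\binom{n+3}{3}\Prob_1(X_n=1)<\infty .
\end{equation}
The walk moves from a vertex to any given neighbor with probability at least $1/(2|S|)$. Hence for every $r$ there is a constant $C_r$ such that
\begin{equation}\label{harnack}
\sum_{x'\in B(x,r)}\g(y,x')\le C_r\,\g(y,x)\qquad\text{for all }x,y\in G.
\end{equation}

A function $F\colon G\to\R$ has \emph{finite energy} if $dF$ is square summable. On a Cayley graph of an amenable group, every harmonic function of finite energy is constant \cite{CG,MS}. We use this theorem through the following standard consequence.

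\begin{lem}\label{energy}
Let $G$ be amenable and not virtually nilpotent. If $F\colon G\to\R$ has finite energy, then $F(x)$ converges as $x$ leaves the finite subsets of $G$.
\end{lem}

\begin{proof}
For finitely supported $f$ we have $2|S|f(x)=\langle df,d\g(x,\cdot)\rangle$. By \eqref{l2}, it follows that $\|f\|_\infty\le C\|df\|_2$ for a constant $C$. Thus every element of the $\ell^2$-closure of $\{df\mid f\text{ is finitely supported}\}$ has the form $dF_0$, where $F_0$ tends to $0$ at infinity. Let $dF_0$ be the orthogonal projection of $dF$ to this closure. Then $F-F_0$ is harmonic and has finite energy, so it is constant.
\end{proof}

\section{Winding numbers and finite presentability}\label{sec:fp}

Throughout this section, $w$ is a winding number on $\Gamma$. We let $\kappa$ be the constant in (W1) and put $r=\kappa+1$. By (W2) and Lemma~\ref{local}, the group $G$ is infinite and
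\begin{equation}\label{nonlocal}
\text{the map } z\mapsto w_z(1)\text{ is not local.}
\end{equation}

By (W1) and Lemma~\ref{local}, for each edge $e=(x,s)$ there is a $k^d$-valued cochain $\beta_e$, supported on the edges meeting $B(x,\kappa)$, such that
\[
\beta_e(z)=w_z(xs)-w_z(x)\qquad\text{for all }z\in Z_1.
\]
Call a path \emph{proper} if it visits each vertex finitely many times. For a proper path $p$, let $\beta_p$ be the sum of the cochains $\pm\beta_e$ over the successive edges of $p$, with the sign given by the direction of travel. This sum is finite on every edge. Since each $w_z$ is finitely supported, we have the following.
\begin{enumerate}
\item[(B1)] If $\beta_p(e)\ne0$, then both endpoints of $e$ lie in $N_r(p)$.
\item[(B2)] If $p$ is a finite path from $x$ to $y$, then $\beta_p(z)=w_z(y)-w_z(x)$ for all $z\in Z_1$. If $p$ is a ray starting at $x$, then $\beta_p(z)=-w_z(x)$.
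\item[(B3)] If $p$ is closed or bi-infinite, then $\beta_p$ vanishes on $Z_1$. Hence $\beta_p=du$ for some function $u\colon G\to k^d$.
\end{enumerate}

\begin{lem}\label{support}
For every $L$ there is $L'\ge L$ with the following property. If $x\in G$ and a cycle $z$ lies in $B(x,L)$, then $w_z$ vanishes outside $B(x,L')$.
\end{lem}

\begin{proof}
By (W1), the function $w_z$ is constant on each component of $\Gamma\setminus B(x,L+\kappa)$. Being finitely supported, it vanishes on the infinite components. The union of the finite components is finite, so it lies in a ball about $x$. The radius of this ball can be chosen independently of $x$, as $G$ acts transitively.
\end{proof}

\begin{lem}\label{oneend}
The group $G$ is one-ended.
\end{lem}

\begin{proof}
Suppose that $\Gamma\setminus K$ has distinct infinite components $Y_1$ and $Y_2$ for some finite set $K$. For $i=1,2$, let $p_i$ be a proper ray that starts at $1$ and eventually stays in $Y_i$. The set
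\[
K'=K\cup\big(N_r(p_1)\setminus Y_1\big)\cup\big(N_r(p_2)\setminus Y_2\big)
\]
is finite. A closed path $z$ in $\Gamma\setminus K'$ lies in one component of $\Gamma\setminus K$, so it misses $Y_i$ for some $i$. Then it misses $N_r(p_i)$, and $w_z(1)=-\beta_{p_i}(z)=0$ by (B1) and (B2). Such closed paths span the cycles avoiding $K'$. In view of Lemma~\ref{local}, this contradicts \eqref{nonlocal}.
\end{proof}

\begin{prop}\label{amen}
If $G$ is amenable, then it is virtually nilpotent.
\end{prop}

\begin{proof}
Suppose that $G$ is amenable and not virtually nilpotent. Let $p^+$ and $p^-$ be independent simple random walks starting at $1$. Let $p$ be the bi-infinite path formed by the reverse of $p^-$ followed by $p^+$. Almost surely these paths are proper. By (B3), there is a unique function $u_p\colon G\to k^d$ such that
\[
du_p=\beta_p=\beta_{p^+}-\beta_{p^-},\qquad u_p(1)=0.
\]
Its values lie in the countable subgroup $A\le k^d$ generated by the values of all the cochains $\beta_e$ on edges.

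Let $q$ be a third independent walk, starting at a vertex $y$. By \eqref{harnack}, for either sign we have
\begin{equation}\label{visits}
\mathbb E\,\#\{n\mid q_n\in N_r(p^\pm)\}\le C_r\sum_x\g(1,x)\g(y,x)=C_r\,\g_2(y)<\infty.
\end{equation}
Thus $q$ almost surely leaves $N_r(p)$ for good. By (B1), the sequence $u_p(q_n)$ is then eventually constant. We denote its final value by $\xi(p,q)$.

\medskip\noindent\emph{Step 1. The value $\xi(p,q)$ depends only on $p$, almost surely.}
Let $\Phi$ be a cylinder event for the pair $(p^+,p^-)$, and let $a\in A$. Put
\[
F(x)=\Prob\big(p\in\Phi\text{ and }u_p(x)=a\big).
\]
If $x$ and $x'$ are adjacent, then (B1) and \eqref{harnack} give
\[
|F(x)-F(x')|\le\Prob\big(x\in N_r(p)\big)\le2C_r\,\g(1,x).
\]
So $F$ has finite energy by \eqref{l2}. By Lemma~\ref{energy}, it has a limit $c(\Phi,a)$ at infinity.

Call a path $q$ \emph{typical} if it is proper and $\xi(p,q)$ is defined for almost every $p$. By Fubini's theorem, the walk from any vertex is almost surely typical. For typical $q$, dominated convergence yields
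\[
\Prob\big(p\in\Phi\text{ and }\xi(p,q)=a\big)=\lim_{n\to\infty}F(q_n)=c(\Phi,a),
\]
where the probability is over $p$ only. The right-hand side does not depend on $q$. As this holds for all $\Phi$ and all $a\in A$, the functions $\xi(\cdot,q)$ for any two typical paths $q$ agree almost everywhere. Let $\xi$ be one of these functions. By Fubini's theorem again, almost every $p$ has the following property: for every $y\in G$, the walk $q$ from $y$ almost surely satisfies $\xi(p,q)=\xi(p)$.

\medskip\noindent\emph{Step 2. The support of $u=u_p-\xi(p)$ has two parts with finite overlap.}
Let $M^\pm$ be the set of vertices $y$ such that, given $p^\pm$, the walk from $y$ visits $N_r(p^\pm)$ with probability at least $1/2$. Clearly $N_r(p^\pm)\subseteq M^\pm$. If $u(y)\ne0$, then by Step 1 the value of $u$ almost surely changes along the walk from $y$. By (B1), this walk must visit $N_r(p^+)\cup N_r(p^-)$. Consequently,
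\begin{equation}\label{suppu}
u=0\quad\text{outside }M^+\cup M^-.
\end{equation}

By \eqref{visits} and Markov's inequality, $\Prob(y\in M^\pm)\le2C_r\g_2(y)$. The random sets $M^+$ and $M^-$ are independent. Therefore the expected number of pairs $(y,y')\in M^+\times M^-$ with $\dist(y,y')\le1$ is at most
\[
4C_r^2\sum_{\dist(y,y')\le1}\g_2(y)\g_2(y'),
\]
which is finite by \eqref{l2} and the Cauchy--Schwarz inequality. We can thus fix $p$ such that \eqref{suppu} holds and only finitely many edges meet both $M^+$ and $M^-$.

\medskip\noindent\emph{Step 3. Cutting $u$.}
Let $f$ equal $u$ on $M^+$ and $0$ elsewhere. If an edge $e$ does not meet $M^+$, then $df(e)=0=\beta_{p^+}(e)$. If $e$ does not meet $M^-$, then $f=u$ at both of its endpoints by \eqref{suppu}, and $\beta_{p^-}(e)=0$. In this case $df(e)=du(e)=\beta_{p^+}(e)$. Hence the cochain $df-\beta_{p^+}$ is finitely supported. By (B2), its value on a cycle $z$ is $w_z(1)$. This contradicts \eqref{nonlocal}.
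\end{proof}

\begin{prop}\label{nonamen}
If $G$ is non-amenable, then it is finitely presented.
\end{prop}

\begin{proof}
Suppose that $G$ is non-amenable and not finitely presented. There is $\lambda>1$ such that
\begin{equation}\label{iso}
|N_1(U)|\ge\lambda|U|\qquad\text{for all finite }U\subseteq G.
\end{equation}
Call a closed path $q=(q_i)_{i\in\Z/\ell\Z}$ \emph{isometric} if $\dist(q_i,q_j)$ equals the distance between $i$ and $j$ in $\Z/\ell\Z$ for all $i,j$. A closed path that is not isometric is split by a shortcut into two shorter closed paths. So a bound on the lengths of isometric closed paths would give a finite presentation of $G$. Hence there are isometric closed paths $q$ of arbitrarily large length $\ell$. The constants $C$, $J$, $R$, $L$, $L'$ below do not depend on $q$.

By (B3), we have $\beta_q=du$ for some $u$. By (B1) and Lemma~\ref{oneend}, we may take $u$ to be finitely supported. For $y\in G$, let $h(y)$ be the distance from $y$ to $q$, and choose an index $\pi(y)$ with $\dist(y,q_{\pi(y)})=h(y)$.

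\medskip\noindent\emph{Step 1. The support of $u$ is thin near some vertex of $q$.}
Put
\[
U_j=\{y\in G\mid u(y)\ne0,\ h(y)>j\}.
\]
For $j\ge r$, property (B1) implies $N_1(U_j)\subseteq U_{j-1}$, so $\lambda|U_j|\le|U_{j-1}|$ by \eqref{iso}. Also $|U_{r-1}|\le|U_r|+|B(1,r)|\ell$. It follows that
\[
|U_j|\le C\lambda^{-j}\ell\qquad\text{for all }j\ge r.
\]
Choose an integer $J\ge r$ with $C\sum_{j>J}(6j+1)\lambda^{1-j}<1$. Call an index $i$ \emph{bad} if it is within distance $3h(y)$ of $\pi(y)$ for some $y\in U_J$. The number of bad indices is at most $\sum_{j>J}(6j+1)|U_{j-1}|<\ell$. After renumbering, we may assume that $0$ is not bad. Represent indices by integers in $(-\ell/2,\ell/2]$. Then
\begin{equation}\label{good}
h(y)>J\ \text{ and }\ |\pi(y)|\le3h(y)\quad\Longrightarrow\quad u(y)=0.
\end{equation}

\medskip\noindent\emph{Step 2. Cutting $u$.}
Let $R=3J+2$. Take $L\ge R$ as in (W2) and $L'$ as in Lemma~\ref{support}, and suppose that $\ell>20L'$. There is a cycle $z$ that lies in $B(q_0,L)$, avoids $B(q_0,R)$, and satisfies $w_z(q_0)\ne0$. Let $m=\lfloor\ell/2\rfloor$. Write $q=q^+q^-$, where $q^+=(q_0,q_1,\dots,q_m)$. Let $f(y)=u(y)$ if $\pi(y)>0$, and let $f(y)=0$ otherwise. We claim that
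\begin{equation}\label{claim}
df(e)=\beta_{q^+}(e)\qquad\text{for every edge $e$ of $z$.}
\end{equation}

Let $y$ and $y'$ be the endpoints of $e$. We have
\begin{equation}\label{far}
R<\dist(q_0,y)\le h(y)+|\pi(y)|,
\end{equation}
and similarly for $y'$. If a vertex $q_i$ is nearest to $y$ or $y'$, or is within distance $r$ of one of them, then $|i|\le2L<\ell/10$. So distances between such vertices are ordinary differences of their indices. There are three cases.

Suppose that $\pi(y),\pi(y')>0$. If $y$ were within distance $r$ of a vertex $q_i$ of $q^-$, we would have $i\le0$, $h(y)\le r$, and $\pi(y)\le\pi(y)-i\le2r$. This is impossible by \eqref{far}, since $3r<R$. Hence $\beta_{q^-}(e)=0$ by (B1), and $df(e)=du(e)=\beta_{q^+}(e)$.

Suppose that $\pi(y),\pi(y')\le0$. The same argument shows that $y\notin N_r(q^+)$. So both sides of \eqref{claim} vanish.

In the remaining case, exactly one of $\pi(y)$ and $\pi(y')$ is positive. Then
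\[
|\pi(y)|\le|\pi(y)-\pi(y')|\le h(y)+h(y')+1\le2h(y)+2.
\]
Together with \eqref{far}, this gives $h(y)>J$. In particular $h(y)\ge2$, so $|\pi(y)|\le3h(y)$. Thus $u(y)=0$ by \eqref{good}. Likewise $u(y')=0$, and so $df(e)=0$. As $h(y)>r$, we also have $\beta_{q^+}(e)=0$. This proves \eqref{claim}.

Now (B2) and \eqref{claim} give
\[
0=df(z)=\beta_{q^+}(z)=w_z(q_m)-w_z(q_0).
\]
But $\dist(q_0,q_m)=m>L'$, so $w_z(q_m)=0$ by Lemma~\ref{support}. This contradicts the choice of $z$.
\end{proof}

Finitely generated virtually nilpotent groups are finitely presented, so we obtain the following.

\begin{cor}\label{fp}
If $\Gamma$ admits a winding number, then $G$ is one-ended and finitely presented.
\end{cor}

\section{Proofs of the main results}

We first relate winding numbers to cohomology.

\begin{lem}\label{towind}
If $H^2(G,kG)$ has a non-zero finite-dimensional invariant subspace $V$, then $\Gamma$ admits a winding number.
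\end{lem}

\begin{proof}
Using Lemma~\ref{H2}, represent a basis of $V$ by the coordinates of an admissible map $\omega\colon Z_1\to k^d$. Since $V$ is invariant, for each $g\in G$ there is a unique matrix $\rho(g)$ such that $z\mapsto\omega(gz)-\rho(g)\omega(z)$ is local. By uniqueness, $\rho$ is a homomorphism $G\to GL_d(k)$. Define
\[
w_z(x)=\rho(x)\,\omega(x^{-1}z).
\]
This function is finitely supported because $\omega$ is admissible.

For $s\in S^{\pm1}$, the map $\theta_s(z)=\rho(s)\omega(s^{-1}z)-\omega(z)$ is local. Choose $\kappa$ so that all these maps vanish on cycles avoiding $B(1,\kappa)$. Since $w_z(xs)-w_z(x)=\rho(x)\theta_s(x^{-1}z)$, property (W1) holds.

The map $\omega$ is not local. By Lemma~\ref{local}, for each $R$ there is a cycle $z$ avoiding $B(1,R)$ with $\omega(z)\ne0$. Then $w_{xz}(x)=\rho(x)\omega(z)\ne0$ for all $x\in G$, which gives (W2).
\end{proof}

The next lemma is of the type proved by Farrell \cite{Far74,Far75} and Margolis \cite{Mar}, and we do not claim it as new. We include a short proof of the form that we need.

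\begin{lem}\label{dimone}
Let $G$ be one-ended and finitely presented. If $H^2(G,kG)$ has a non-zero finite-dimensional invariant subspace $V$, then $\dim H^2(G,kG)=1$.
\end{lem}

\begin{proof}
Let $F_2\to F_1\to F_0\to k\to0$ be an exact sequence with each $F_i$ finitely generated and free over $kG$. Regard the duals $F_i^*=\Hom_G(F_i,kG)$ as left modules by means of inversion. Let $M$ be the cokernel of $F_1^*\to F_2^*$, so that $V\subseteq H^2(G,kG)\subseteq M$. As $G$ is one-ended, $H^0(G,kG)=H^1(G,kG)=0$. Hence
\[
0\to F_0^*\to F_1^*\to F_2^*\to M\to0
\]
is a free resolution. Dualizing it, we find that
\[
H^2(G,\Hom_k(M,kG))\cong\Ext^2_{kG}(M,kG)\cong k.
\]

Choose a linear retraction $\tau\colon M\to V$. For a linear map $f\colon V\to kG$, define $\tilde f\colon M\to kG$ by letting the coefficient of $x$ in $\tilde f(m)$ be the coefficient of $x$ in $f(x\tau(x^{-1}m))$. Only finitely many of these coefficients are non-zero, because $V$ is finite-dimensional. The map $\tilde f$ extends $f$, and $f\mapsto\tilde f$ commutes with the action $(gf)(v)=gf(g^{-1}v)$. Thus $\Hom_k(V,kG)$ is a direct summand of the $G$-module $\Hom_k(M,kG)$. Since $\Hom_k(V,kG)\cong V^*\otimes kG$ is free of rank $\dim V$, we conclude that $\dim V\cdot\dim H^2(G,kG)\le1$.
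\end{proof}

We use the following special case of the main result of \cite{Bow}.

\begin{thm}[Bowditch]\label{bow}
If $G$ is finitely presented and $\dim H^2(G,kG)=1$ for some field $k$, then $G$ is a virtual surface group.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{geom}]
If $G$ is a virtual surface group, then $H^2(G,kG)\cong k$ by Shapiro's lemma and Poincar\'e duality. In view of Lemma~\ref{towind}, it remains to show that if $\Gamma$ admits a winding number $w$, then $G$ is a virtual surface group.

By Corollary~\ref{fp}, the group $G$ is one-ended and finitely presented. So there is $L$ such that $Z_1$ is spanned by the translates of finitely many cycles $z_1,\dots,z_n$ lying in $B(1,L)$. For $x\in G$, put $\omega_x(z)=w_{xz}(x)$. By Lemma~\ref{support}, each $\omega_x$ is admissible, and $\omega_x(gz_i)=0$ whenever $g\notin B(1,L')$. Hence the coordinates of all the maps $\omega_x$ span a finite-dimensional space.

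By (W1), the map
\[
z\mapsto\omega_x(z)-\omega_1(xz)=w_{xz}(x)-w_{xz}(1)
\]
is local. By Lemma~\ref{H2}, the classes of the coordinates of $\omega_1$ therefore generate a finite-dimensional invariant subspace of $H^2(G,kG)$. This subspace is non-zero by \eqref{nonlocal}. Lemma~\ref{dimone} and Theorem~\ref{bow} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{domain}]
Let $k$ be the field of fractions of $\Lambda$. An admissible map over $\Lambda$ extends linearly to an admissible map over $k$. If the extension is local, then it vanishes on all cycles avoiding some ball, and so the original map is local by Lemma~\ref{local}. By Lemma~\ref{H2}, we obtain an equivariant embedding $H^2(G,\Lambda G)\to H^2(G,kG)$. A non-zero invariant submodule of finite rank would span a non-zero finite-dimensional invariant subspace of $H^2(G,kG)$, contrary to Theorem~\ref{main}.
\end{proof}

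We end by showing that Theorem~\ref{main} does not extend to countable groups.

\begin{ex}\label{ex}
Let $T$ be a countably infinite direct sum of groups of order $2$, and let $G=\Z\times T$. We have $H^1(\Z,kG)\cong kT$, and $H^i(\Z,kG)=0$ for $i\ne1$. The Lyndon--Hochschild--Serre spectral sequence gives $H^2(G,kG)\cong H^1(T,kT)$. This space is non-zero, since a countably infinite locally finite group has infinitely many ends. As $G$ is abelian, right and left multiplication on $kG$ agree, so $G$ acts trivially on $H^2(G,kG)$. Thus every line in $H^2(G,kG)$ is invariant, although $G$ is not a virtual surface group.
\end{ex}

\end{document}
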